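\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathsf E}
\newcommand{\M}{\mathsf M}
\newcommand{\step}[2]{\par\medskip\noindent{\bf step #1} #2.}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Universal structure of super critical blow up]{On the universal structure of blow up for the energy super critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions of
$$\pa_tu=\Delta u+u^p,\qquad p>5,$$
in any dimension $d\ge3$, with no assumption of symmetry, energy or blow up rate. We first prove a differential Harnack inequality and a scale invariant energy bound whose constants depend only on $d$ and $p$. The Harnack inequality fails for $p=5$. It implies that every singularity, of type I or type II, is pointwise at least as large as a self similar one. We then classify concentration in the self similar zone for $d=3$. Outside a set of renormalized times of finite measure, the solution resolves into a self similar profile with a bounded number of singular points, each of which carries exactly one rescaled copy of the radial ground state.
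\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the equation
\begin{equation}\label{heat}
\pa_tu=\Delta u+|u|^{p-1}u,\qquad z=(x,t)\in\R^d\times\R .
\end{equation}
It is the gradient flow of the energy with density
$$\mathcal E(u)=\frac12|\nabla u|^2-\frac{|u|^{p+1}}{p+1},$$
and it is invariant under the rescalings
$$u_{z,r}(x',t')=r^\al u(x+rx',t+r^2t'),\qquad \al=\frac2{p-1}.$$
It is energy super critical when $p>p_S=\frac{d+2}{d-2}$.

We say that $(a,T)$ is a \emph{blow up point} of $u$ if $u$ is a classical solution in $B_{2R}(a)\times(T-4R^2,T)$ for some $R>0$ and is unbounded in every neighborhood of $(a,T)$. The renormalized solution
\begin{equation}\label{defw}
w(y,s)=\la^\al u(a+\la y,t),\qquad \la=\sqrt{2(T-t)}=e^{-s},
\end{equation}
satisfies
\begin{equation}\label{eqw}
\pa_sw=\Delta w-\Lambda w+|w|^{p-1}w,\qquad \Lambda=\al+y\cdot\nabla .
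\end{equation}
We ask what can be said of an \emph{arbitrary} singularity of a nonnegative solution.

\subsection{Type I and type II blow up}

Blow up is of type I if $(T-t)^{\al/2}\|u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise. For $p<p_S$, the theory of Giga and Kohn \cite{GK1,GK2,GK3} is complemented by universal estimates. The Liouville theorem of Quittner \cite{Qu} and the method of Pol\'a\v cik, Quittner and Souplet \cite{PQS} bound every nonnegative solution in terms of the distance to the boundary of its space-time domain. For $p\ge p_S$, positive stationary solutions exist and rule out such a bound.

\smallskip
\noindent{\em Special solutions}. For $d=3$ and $p>5$, two stationary solutions play a central role. One is the radial ground state $Q$, with $\Delta Q+Q^p=0$ and $Q(0)=1$. The other is the singular solution $\Phi_*$. We write
$$Q_\mu(x)=\mu^{-\al}Q(x/\mu),\qquad \Phi_*(x)=c_\infty|x|^{-\al},\qquad c_\infty^{p-1}=\al(1-\al).$$
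The function $Q$ is positive and strictly decreasing, and $Q/\Phi_*\to1$ at infinity \cite{JL}. Collot, Rapha\"el and Szeftel \cite{CRS} glued $Q_{\mu_n}$ to $\Phi_*$ to obtain a sequence $\Phi_n$ of stationary solutions of \eqref{eqw}, whose existence goes back to \cite{Tr,BQ}. They proved that $\Phi_n$ is stable in codimension $n$ without symmetry. In higher dimensions, type II solutions have been constructed in \cite{HV,Co,DMWZ}, among other works. Type II blow up at space infinity occurs for all $p>p_S$ \cite{QS}.

\smallskip
\noindent{\em General solutions}. The radial case was classified by Matano and Merle \cite{MM1,MM2} by means of intersection numbers. Without symmetry, the main available tool is the $\varepsilon$-regularity theory based on monotonicity formulas, see \cite{Pa,CDZ,BS,So,MT}. It requires smallness of an energy, and the resulting global estimates depend on the solution. We refer to \cite{WWW1,WWW2} for recent results on the constant profile, and to \cite{QS} for the limitations of the classical gradient estimates obtained from the maximum principle.

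\subsection{Statement of the results}

Throughout the paper we assume
\begin{equation}\label{hyp}
d\ge3,\qquad p>5 .
\end{equation}
We use the parabolic distance $\|z\|=\max(|x|,|t|^{1/2})$ and the cylinders
$$K_r(z)=B_r(x)\times(t-r^2,t+r^2),\qquad P_r(z)=B_r(x)\times(t-r^2,t].$$
Our first result says that, although $u$ itself cannot be bounded, its variations are universally controlled by its size.

\begin{theorem}[Universal estimates]\label{thmA}
Assume \eqref{hyp}. There is $C=C(d,p)$ such that the following holds for every nonnegative classical solution $u$ of \eqref{heat}.

\noindent{\em 1. Differential Harnack inequality}: if $u$ is defined in $P_R(z)$, then at the point $z$
\begin{equation}\label{harnack}
|\nabla u|\le C\,(u+R^{-\al})^{\frac{p+1}2},\qquad
|\pa_tu|+|\nabla^2u|\le C\,(u+R^{-\al})^{p}.
\end{equation}
\noindent{\em 2. Energy bound}: if $u$ is defined in $K_{2R}(z)$, then
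\begin{equation}\label{energy}
\iint_{K_R(z)}\big(|\nabla u|^2+u^{p+1}+R^2|\pa_tu|^2\big)\le CR^{d-2\al}.
\end{equation}
\end{theorem}

The estimate \eqref{harnack} involves only the past, so it holds up to the blow up time.

\begin{corollary}[Universal lower bound]\label{cor}
Assume \eqref{hyp} and let $u\ge0$ be a solution in $B_{2R}(a)\times(T-4R^2,T)$. Then $\ell=(u+R^{-\al})^{-1/\al}$ satisfies
\begin{equation}\label{lip}
|\ell(z)-\ell(z')|\le C\|z-z'\|\quad\text{on } B_R(a)\times(T-R^2,T).
\end{equation}
In particular $u$ extends continuously to $t=T$ with values in $[0,\infty]$. If $(a,T)$ is a blow up point, then for some $c=c(d,p)>0$
\begin{equation}\label{lower}
u(x,t)\ge\frac{c}{(|x-a|^2+T-t)^{\frac1{p-1}}}\quad\text{whenever } |x-a|^2+T-t\le cR^2 .
\end{equation}
\end{corollary}

In dimension three, these estimates lead to a classification.

\begin{theorem}[Resolution of blow up in $\R^3$]\label{thmB}
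Let $d=3$ and $p>5$. There is $N=N(p)$ with the following property. Let $(a,T)$ be a blow up point of a solution $u\ge0$, and let $w$ be given by \eqref{defw}. There is a set $\mathcal T\subset\R$ of finite measure such that every sequence $s_k\to+\infty$ with $s_k\notin\mathcal T$ has a subsequence along which the following holds.

\noindent{\em 1. Self similar profile}: there are distinct points $y_1,\dots,y_J\in B_N$, with $0\le J\le N$, and a smooth solution $W\ge c(1+|y|)^{-\al}$ of
$$\Delta W-\Lambda W+W^p=0\quad\text{in }\R^3\setminus\{y_1,\dots,y_J\}$$
such that $W(y)/\Phi_*(y-y_j)\to1$ as $y\to y_j$.

\noindent{\em 2. One ground state at each singular point}: there are $y_{j,k}\to y_j$ and $\mu_{j,k}\to0$ such that, uniformly on compact subsets of $\R^3$,
\begin{equation}\label{resolution}
\frac{w(y,s_k)}{\prod_{j=1}^JQ_{\mu_{j,k}}(y-y_{j,k})}\ \longrightarrow\ \frac{W(y)}{\prod_{j=1}^J\Phi_*(y-y_j)} .
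\end{equation}
The right-hand side is extended by continuity at the points $y_j$.

Moreover, $J=0$ for all these sequences if and only if blow up is of type I in the self similar zone, that is, $\limsup_{s\to+\infty}\sup_{B_A}w(\cdot,s)<\infty$ for every $A>0$.
\end{theorem}

\medskip
{\it Comments on the results}.

\smallskip
\noindent{\it 1. On the assumptions}. All statements are local, so they apply in the interior of any domain, with any boundary condition. They hold on both sides of the Joseph--Lundgren exponent. We know of no earlier estimate of the form \eqref{harnack} for super critical exponents. It is false for $p=5$ in every dimension $d\ge3$: the stationary solution $(1+\frac13(x_1^2+x_2^2+x_3^2))^{-1/2}$ violates it as $R\to\infty$. The lower bound \eqref{lower} is attained, up to a constant, by the self similar solutions with profile $\Phi_n$.

\smallskip
\noindent{\it 2. On the exponent five}. Positivity gives a universal local bound on $u$ in $L^p$ for free. The difficulty is to gain one power and reach the energy. If the energy is much larger than the $L^p$ norm allows, we show that it concentrates in codimension larger than two. On the other hand, the stress tensor of the limiting energy measure is proportional to $\mathsf a-\frac{p-1}{2(p+1)}\mathrm{Id}$, where $\mathsf a\ge0$ has trace one. For $p>5$ its kernel has dimension at most two, which forbids such a concentration. This argument gives an $\varepsilon$-regularity theorem at the level of $L^p$, valid also for sign changing solutions (Proposition \ref{key}).

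\smallskip
\noindent{\it 3. On the resolution}. As $n\to\infty$, the profiles $\Phi_n$ of \cite{CRS} degenerate exactly as in \eqref{resolution}, with $J=1$ and $W=\Phi_*$. Theorem \ref{thmB} shows that this gluing is the only mechanism of concentration in the self similar zone. At the times considered there are no non radial bubbles, no towers and no clusters. The closest earlier result is the radial description of type II blow up by $Q$ and $\Phi_*$ in \cite{MM1,MM2}.

\smallskip
\noindent{\it 4. On the method}. The use of defect measures and of their stress tensor goes back to Lin \cite{Li}, and to Wang and Wei \cite{WW} for the Lane--Emden equation, under an energy bound. The rank theorem we need is due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler \cite{ADHR}, after \cite{DR}. We also use the Giga--Kohn energy, the choice of good spheres in dimension three as in \cite{SZ}, a rigidity theorem of Bidaut-V\'eron and V\'eron \cite{BV}, and the symmetry theorem of Zou \cite{Zo}.

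\smallskip
\noindent{\it 5. What is not proved}. We do not decide whether $J\ge1$ occurs for the Cauchy problem with well localized data. We do not prove that $W$ is independent of the sequence. Theorem \ref{thmB} does not describe the bubbles at the times of $\mathcal T$, nor the region $|x-a|\gg\sqrt{T-t}$.

\subsection*{Notations}
We have $0<\al<\frac12$ and $\al p=2+\al$. The center of a ball or cylinder is omitted when it is the origin. Constants $c,C$ depend only on $d$ and $p$ unless stated otherwise. We pass to subsequences without relabeling. Convergence \emph{in $[0,\infty]$} means locally uniform convergence of maps into this compact interval.

We use two standard parabolic estimates. Let $0<R'<R$. If a solution satisfies $|u|\le A$ in $K_R$, then
\begin{equation}\label{linear}
\sup_{K_{R'}}(|u|+|\nabla u|)\le C(A,R,R')\iint_{K_R}|u| .
\end{equation}
If $|u|\le A$ in $P_R$, then $u,\nabla u,\nabla^2u,\pa_tu$ are bounded in a H\"older norm on $P_{R'}$, in terms of $A,R,R'$.

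\subsection*{Organization of the paper}
Section \ref{sec2} contains the main estimate, which controls the energy by the $L^p$ norm. In section \ref{sec3} we combine it with positivity and prove Theorem \ref{thmA} and Corollary \ref{cor}. Section \ref{sec4} is devoted to dimension three and Theorem \ref{thmB}.

\section{Control of the energy by the $L^p$ norm}\label{sec2}

In this section solutions may change sign. For a solution defined near $\overline{K_{8r}(z)}$, set
\begin{align*}
\E(z,r)&=\iint_{K_1}\big(|\nabla u_{z,r}|^2+|u_{z,r}|^{p+1}\big)=r^{2\al-d}\iint_{K_r(z)}\big(|\nabla u|^2+|u|^{p+1}\big),\\
\M(z,r)&=\iint_{K_8}\big(|u_{z,r}|+|u_{z,r}|^{p}\big)=r^{\al-d}\iint_{K_{8r}(z)}\big(r^{-2}|u|+|u|^p\big).
\end{align*}

\begin{proposition}[Gain of one power]\label{key}
Assume \eqref{hyp}. There are $C,\varepsilon_0>0$ such that every solution defined near $\overline{K_8}$ satisfies, with $\E=\E(0,1)$ and $\M=\M(0,1)$,
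$$\E\le C(\M^2+\M^{p+2}).$$
If moreover $\M\le\varepsilon_0$, then $\sup_{K_1}(|u|+|\nabla u|)\le C\M$.
\end{proposition}

\subsection{Two preliminary lemmas}

\begin{lemma}[Local energy inequality]\label{lemen}
Let $u$ be a solution in an open set and let $\zeta$ be a test function in this set. Then
$$\sup_t\int\mathcal E(u)\zeta^2dx+\iint|\pa_tu|^2\zeta^2\le C(\zeta)\iint_{\operatorname{supp}\zeta}\big(|\nabla u|^2+|u|^{p+1}\big).$$
\end{lemma}

\begin{proof}
The function $H(t)=\int\mathcal E(u)\zeta^2dx$ has compact support, and
$$H'=-\int|\pa_tu|^2\zeta^2-2\int\zeta\,\pa_tu\,\nabla u\cdot\nabla\zeta+\int\mathcal E(u)\,\pa_t(\zeta^2).$$
Apply Young's inequality to the middle term and integrate in time.
\end{proof}

\begin{lemma}[Rank and dimension, \cite{ADHR}]\label{lemrank}
Let $\omega$ be a finite positive measure on an open subset of $\R^d$. Let $S\in L^1(\omega;\R^{d\times d})$ and $f\in L^1(\omega;\R^d)$ satisfy $\Div(S\omega)=f\omega$ in the sense of distributions. If $1\le j\le d$ and $\operatorname{rank}S\ge j$ holds $\omega$-a.e., then $\omega$ vanishes on Borel sets of zero Hausdorff measure $\mathcal H^j$.
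\end{lemma}

This is \cite[Theorem 1.3]{ADHR} for the operator $(S,f)\mapsto\Div S-f$. The $j$-dimensional wave cone of this operator consists of the pairs for which $\ker S$ meets every $j$-plane nontrivially, that is, $\operatorname{rank}S<j$. Sets of zero $\mathcal H^j$ measure are negligible for the integral geometric measure used there.

\subsection{Proof of Proposition \ref{key}}

Call $(z,r)$ \emph{active} if $\max_{\overline{K_2}}|u_{z,r}|\ge1$. If $(z,r)$ is not active, \eqref{linear} gives
\begin{equation}\label{inactive}
\sup_{K_1}(|u_{z,r}|+|\nabla u_{z,r}|)\le C\M(z,r),\qquad \E(z,r)\le C\M(z,r)^2 .
\end{equation}
It is therefore enough to prove a universal bound, on active pairs, for
$$\Psi(z,r)=\frac{\E(z,r)+\M(z,r)^2}{\M(z,r)^{p+2}} .$$
Indeed, such a bound gives both $\E\le C\M^{p+2}$ and $\M^{-p}\le C$ for active pairs. Assume by contradiction that there are solutions $u_k$ for which $(0,1)$ is active and $\Psi_k(0,1)\to\infty$.

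\step{1}{Choice of an extremal cylinder}
Call $(z,r)$ \emph{admissible} if $K_{8r}(z)\subset K_8$. For fixed $k$, the admissible active pairs form a compact set, because they satisfy $r^\al\max_{\overline{K_8}}|u_k|\ge1$. The function $\Psi_k$ is continuous on this set. After rescaling at a maximum point, we may assume that
\begin{equation}\label{maximal}
\Psi_k(z,r)\le\Psi_k(0,1)\quad\text{for all admissible active }(z,r).
\end{equation}
Write $\E_k=\E_k(0,1)$, $\M_k=\M_k(0,1)$ and $G_k=\E_k+\M_k^2$. By \eqref{inactive} and \eqref{maximal}, every admissible pair satisfies
\begin{equation}\label{star}
\E_k(z,r)\le C\M_k(z,r)^2+G_k\Big(\frac{\M_k(z,r)}{\M_k}\Big)^{p+2},\qquad \M_k(z,r)\le r^{\al-d-2}\M_k .
\end{equation}
Taking $r=\frac18$ and covering $K_6$, we obtain
\begin{equation}\label{doubling}
\iint_{K_6}\big(|\nabla u_k|^2+|u_k|^{p+1}\big)\le CG_k .
\end{equation}

\step{2}{Potential estimate}
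Let $f_k=\M_k^{-1}|u_k|^{p-1}u_k\mathbf 1_{K_8}$, so that $\|f_k\|_{L^1}\le1$. We may assume that $|f_k|\,dz$ converges weakly to a measure $\nu$ on $\overline{K_8}$. Let $\Gamma$ be the heat kernel. The function $u_k/\M_k-\Gamma*f_k$ is caloric in $K_8$ and bounded in $L^1(K_8)$. Hence
$$|u_k|/\M_k\le C+\Gamma*|f_k|\quad\text{in }K_7 .$$
The bound $\Gamma(z)\le C\|z\|^{-d}$ gives
$$\iint_{K_{8r}(z)}\Gamma(\cdot-z')\le Cr^{d+2}(r+\|z-z'\|)^{-d}.$$
Consequently, if $z_k\to z\in K_5$ and $0<r\le\frac18$,
\begin{equation}\label{potential}
\limsup_{k\to\infty}\frac{\M_k(z_k,r)}{\M_k}\le Cr^\al\,\Pi_r(z),\qquad \Pi_r(z)=1+\int\frac{d\nu(z')}{(r+\|z-z'\|)^d}.
\end{equation}

\step{3}{Exclusion of the linear regime}
We claim that $G_k/\M_k^2\to\infty$. Otherwise $G_k\le C_1\M_k^2$ along a subsequence. Then $\Psi_k(0,1)\le C_1\M_k^{-p}$, so $\M_k\to0$. By \eqref{doubling} and H\"older's inequality,
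$$\iint_{K_6}|f_k|\lesssim\M_k^{\frac{2p}{p+1}-1}\to0 .$$
Thus $\nu(K_6)=0$, and $\Pi_r\le C$ on $K_5$.

Since $(0,1)$ is active and $\M_k\to0$, \eqref{linear} shows that $u_k$ is not bounded in $K_4$. Choose $z_k\in K_4$ with $|u_k(z_k)|\to\infty$ and $z_k\to z$. For fixed $r\le\frac18$ and large $k$, the pair $(z_k,r)$ is admissible and active. By \eqref{maximal},
$$\M_k(z_k,r)^{-p}\le\Psi_k(z_k,r)\le C_1\M_k^{-p}.$$
Together with \eqref{potential}, this gives $C_1^{-1/p}\le Cr^\al$, which is false for small $r$. The claim follows, and in particular $\E_k/G_k\to1$.

\step{4}{The defect measure}
Testing Kato's inequality $\pa_t|u_k|\le\Delta|u_k|+|u_k|^p$ with a cut off function gives $\int_{B_6}|u_k(t)|\le C\M_k$ for $|t|<36$. For every $\delta>0$ we have the interpolation inequality
$$\int_{B_6}v^2\le\delta\int_{B_6}|\nabla v|^2+C_\delta\Big(\int_{B_6}|v|\Big)^2 .$$
By \eqref{doubling} and step 3, we infer
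\begin{equation}\label{L2small}
\iint_{K_6}u_k^2=o(G_k).
\end{equation}
We may assume that, weakly as measures on $K_6$,
$$G_k^{-1}|u_k|^{p+1}\rightharpoonup\omega,\qquad G_k^{-1}\nabla u_k\otimes\nabla u_k\rightharpoonup A .$$
For a test function $\varphi$ in $K_6$, multiplying \eqref{heat} by $u_k\varphi$ yields
$$\iint(|\nabla u_k|^2-|u_k|^{p+1})\varphi=\frac12\iint u_k^2(\pa_t\varphi+\Delta\varphi)=o(G_k).$$
Hence $\tr A=\omega$. We can therefore write $A=\mathsf a\,\omega$, where $\mathsf a$ is symmetric, nonnegative and of trace one. It also follows that
\begin{equation}\label{nonzero}
\omega(\overline{K_1})\ge\frac12,\qquad G_k^{-1}\mathcal E(u_k)\rightharpoonup c_p\,\omega,\qquad c_p=\frac{p-1}{2(p+1)} .
\end{equation}

Apply Lemma \ref{lemen} with $\zeta$ supported in $K_6$ and equal to $1$ on $K_5$. Its first term and \eqref{nonzero} show that the time marginal of $\omega|_{K_5}$ is at most $C\,dt$. Thus $\omega|_{K_5}=\omega_t\,dt$ for a family of finite measures $\omega_t$ on $B_5$. Its second term and the Cauchy--Schwarz inequality show that, along a subsequence,
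$$G_k^{-1}\pa_tu_k\nabla u_k\rightharpoonup f\omega\quad\text{on }K_5,\qquad f\in L^2(\omega).$$
We pass to the limit in the identity
$$\Div\big(\nabla u_k\otimes\nabla u_k-\mathcal E(u_k)\mathrm{Id}\big)=\pa_tu_k\nabla u_k .$$
Using a countable dense family of test fields, we find for almost every $t$
$$\Div\big((\mathsf a-c_p\mathrm{Id})\,\omega_t\big)=f\omega_t\quad\text{in }B_5 .$$
Now $p>5$ means exactly that $3c_p>1=\tr\mathsf a$. So the multiplicity of $c_p$ as an eigenvalue of $\mathsf a$ is at most two, and $\operatorname{rank}(\mathsf a-c_p\mathrm{Id})\ge d-2$. By Lemma \ref{lemrank},
\begin{equation}\label{diffuse}
\text{for a.e. }t,\quad\omega_t\text{ vanishes on $\mathcal H^{d-2}$-negligible sets}.
\end{equation}

\step{5}{Dimension of the defect measure}
Divide \eqref{star} by $G_k$ and use \eqref{potential} and step 3. Since $\al p=2+\al$, we get for $z\in K_5$ and $r\le\frac18$
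\begin{equation}\label{density}
\omega(K_r(z))\le Cr^{d-2\al}\big(r^\al\Pi_r(z)\big)^{p+2}=Cr^{d+2+\al}\,\Pi_r(z)^{p+2}.
\end{equation}
Consider the Borel set
$$Z=\Big\{z\in K_5:\ \limsup_{r\to0}r^{-d}\nu(K_r(z))=\infty\Big\}.$$
If $z\in K_5\setminus Z$, a dyadic decomposition gives $\Pi_r(z)\le C_z|\log r|$. Then $\omega(K_r(z))=o(r^{d+2})$ by \eqref{density}. As $K_5$ can be covered by $O(r^{-d-2})$ cylinders of radius $r$, such points carry no mass: $\omega(K_5\setminus Z)=0$.

Let $\delta>0$. The Vitali covering lemma for the parabolic distance provides disjoint cylinders $K_{r_i}(z_i)$ such that $r_i^d\le\delta\,\nu(K_{r_i}(z_i))$ and the $K_{5r_i}(z_i)$ cover $Z$. Hence $\sum r_i^d\le\delta$. The Hausdorff content of the time slices $Z_t$ then satisfies
$$\int^*\mathcal H^{d-2}_\infty(Z_t)\,dt\le C\sum r_i^{d-2}r_i^2\le C\delta .$$
So $\mathcal H^{d-2}(Z_t)=0$ for almost every $t$, and \eqref{diffuse} yields $\omega(Z)=0$. Therefore $\omega(K_5)=0$, which contradicts \eqref{nonzero}. This proves Proposition \ref{key}. \qed

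\section{Universal estimates}\label{sec3}

From now on all solutions are nonnegative. We first prove \eqref{energy}. We then use it to localize the Giga--Kohn monotonicity formula, which carries smallness up to the final time.

\subsection{The energy bound}

\begin{proof}[Proof of \eqref{energy}]
By scaling, assume that $u$ is defined in $K_2$. Choose $\zeta\ge0$ compactly supported in $K_2$, equal to $1$ on $K_{3/2}$, with $|\pa_t\zeta+\Delta\zeta|\le C\zeta^{1/p}$. A large power of a cut off function will do. Then
$$\iint u^p\zeta=-\iint u(\pa_t\zeta+\Delta\zeta)\le C\Big(\iint u^p\zeta\Big)^{1/p},$$
and hence
\begin{equation}\label{Lp}
\iint_{K_{3/2}}u^p\le C .
\end{equation}
Thus $\M(z,\frac1{32})\le C$ for all $z\in K_{5/4}$. Proposition \ref{key} and a covering give $\iint_{K_{5/4}}(|\nabla u|^2+u^{p+1})\le C$. Lemma \ref{lemen} then bounds $\iint_{K_1}|\pa_tu|^2$.
\end{proof}

\subsection{Localized monotonicity}

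Let $L\ge2$, let $u$ be a solution in $B_{2L}(a)\times(T-1,T)$, and let $w$ be given by \eqref{defw}. Fix a smooth function $0\le\chi\le1$ supported in $B_1$ and equal to $1$ on $B_{1/2}$. For $s\ge0$, set
$$\psi=\chi(e^{-s}y/L),\qquad \rho=e^{-|y|^2/2},\qquad d\gamma=\psi^2\rho\,dy,$$
$$E(s)=\int\Big(\mathcal E(w)+\frac\al2w^2\Big)d\gamma,\qquad I(s)=\int w^2d\gamma,\qquad D(s)=\int|\pa_sw|^2d\gamma .$$

\begin{lemma}[Lyapounov control]\label{lemmono}
The following holds with constants independent of $u$ and $L$.

\noindent{\em 1. Dissipation}: $\int_1^\infty D\,ds\le C$. Moreover, there is a set $\mathcal T$ of measure at most $C$ such that
\begin{equation}\label{good}
\int\big(|\pa_sw|^2+|\nabla w|^2+w^2\big)d\gamma\le C\quad\text{for all }s\in[1,\infty)\setminus\mathcal T .
\end{equation}
\noindent{\em 2. Smallness}: if $\eta=\max(E(0),0)+L^{-1}$, then $\sup_{s\ge0}I(s)\le C(\eta+\eta^{\frac2{p+1}})$.
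\end{lemma}

\begin{proof}
\step{1}{Error terms}
Let $h=|\nabla w|^2+w^2+w^{p+1}$. For $s_0\ge0$ and $A\ge1$, consider the region
$$s_0\le s\le s_0+1,\qquad |y|\le\min(A,Le^s).$$
In the original variables, it is covered by $CA^d$ cylinders of radius $e^{-s_0}/10$ to which \eqref{energy} applies. So the integral of $h$ over this region is at most $CA^d$. Summing against the Gaussian weight, we obtain
\begin{equation}\label{errors}
\int_{s_0}^{s_0+1}|E|\,ds\le C,\qquad\int_0^\infty g\,ds\le\frac CL,\qquad g(s)=\int_{\frac12Le^s\le|y|\le Le^s}h\rho\,dy .
\end{equation}
The derivatives $\nabla\psi$ and $\pa_s\psi$ are bounded and supported in the annulus defining $g$. Write \eqref{eqw} as $\pa_sw=\rho^{-1}\Div(\rho\nabla w)-\al w+w^p$, and multiply by $\pa_sw\,\psi^2\rho$ and by $w\psi^2\rho$. This gives
\begin{gather}
E'\le-\tfrac12D+Cg,\label{mono1}\\
\int w\,\pa_sw\,d\gamma=-2E+\frac{p-1}{p+1}\int w^{p+1}d\gamma+O(g).\label{mono2}
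\end{gather}

\step{2}{Dissipation}
By \eqref{errors}, every unit interval contains a time at which $|E|\le C$. Integrating \eqref{mono1} from such a time in $[0,1]$ gives $E\le C$ on $[1,\infty)$. Integrating up to arbitrarily large such times gives $\int_1^\infty D\le C$.

The set $\mathcal T=\{s\ge1:D+g>1\}$ has measure at most $C$. For $s\ge1$ outside $\mathcal T$, \eqref{mono2} shows that $X=\int w^{p+1}d\gamma$ satisfies $X\le C+CI^{1/2}\le C+CX^{1/(p+1)}$. So $X\le C$, and \eqref{good} follows from $E\le C$.

\step{3}{Smallness}
By \eqref{errors} and \eqref{mono1}, $E\le C\eta$ for all $s\ge0$. By \eqref{mono2} and H\"older's inequality, $I'\ge cI^{\frac{p+1}2}-4E-Cg$. Hence there is $C_1$ such that, for $s\ge s_1\ge0$,
$$I(s)\ge Y(s):=I(s_1)-C_1\eta+\int_{s_1}^s\big(cI^{\frac{p+1}2}-C_1\eta\big).$$
If $Y(s_1)>(2C_1\eta/c)^{\frac2{p+1}}$, then $Y$ increases and satisfies $Y'\ge\frac c2Y^{\frac{p+1}2}$. It then blows up in finite time, which is impossible. This gives the bound on $I(s_1)$.
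\end{proof}

\subsection{From one point to a cylinder}

\begin{proposition}[Propagation of smallness]\label{propH}
There are $\varepsilon_1>0$ and $R_1\ge1$ such that every nonnegative solution in $P_{R_1}$ with $u(0,0)\le\varepsilon_1$ satisfies $u\le1$ in $P_1$.
\end{proposition}

\begin{proof}
Otherwise there are solutions $u_k\ge0$ in $P_k$ with $u_k(0,0)\to0$ and $\sup_{P_1}u_k>1$.

\step{1}{Smallness in the past}
Let $\Gamma_R$ be the Dirichlet heat kernel of $B_R$. For $k>R$, the comparison principle gives
$$u_k(0,0)\ge\int_{-R^2}^0\int_{B_R}\Gamma_R(0,x,-t)\,u_k^p(x,t)\,dx\,dt .$$
The kernel is continuous and positive for $|x|<R$ and $t<0$. Thus $u_k\to0$ in $L^p_{\rm loc}(\R^d\times(-\infty,0))$. By the second part of Proposition \ref{key}, $u_k$ and $\nabla u_k$ tend to zero locally uniformly in $\{t<0\}$.

\step{2}{Smallness at all scales}
Fix $L$ and apply Lemma \ref{lemmono} to $u_k$ with center $(a,T)\in\overline{P_2}$. The quantity $E(0)$ involves only the time $T-\frac12\le-\frac12$. By step 1, it tends to zero uniformly in $(a,T)$. Letting $k\to\infty$ and then $L\to\infty$, we obtain
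\begin{equation}\label{allscales}
\sup_{(a,T)\in\overline{P_2}}\ \sup_{0<\la\le1}\ \la^{2\al-d}\int_{B_\la(a)}u_k^2\Big(x,T-\frac{\la^2}2\Big)dx\to0 .
\end{equation}

\step{3}{Contradiction}
Let $\theta_k\in[1,2)$ maximize $(2-\theta)^\al\max_{\overline{P_\theta}}u_k$ over $[1,2]$. Let $z_k$ be a maximum point of $u_k$ on $\overline{P_{\theta_k}}$, and set $r_k=u_k(z_k)^{-1/\al}$. The maximum over $\theta$ exceeds $1$, so $r_k\le2-\theta_k\le1$. Since $P_{r_k/2}(z_k)\subset\overline{P_{\theta_k+r_k/2}}$, the solution $v_k=(u_k)_{z_k,r_k}$ satisfies
$$v_k(0,0)=1,\qquad v_k\le2^\al\quad\text{in }P_{1/2}.$$
By parabolic regularity, $v_k\ge\frac12$ in $P_\delta$ for some $\delta\in(0,1)$ independent of $k$. This contradicts \eqref{allscales} with $(a,T)=z_k$ and $\la=\delta r_k$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of \eqref{harnack}]
Let $\delta=\min(\varepsilon_1^{1/\al},R_1^{-1})$ and $r=\delta\,(u(z)+R^{-\al})^{-1/\al}$. Then $R_1r\le R$ and $u_{z,r}(0,0)\le\varepsilon_1$. By Proposition \ref{propH}, $u_{z,r}\le1$ in $P_1$. Parabolic regularity gives, at the point $z$,
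$$|\nabla u|\le Cr^{-\al-1},\qquad|\pa_tu|+|\nabla^2u|\le Cr^{-\al-2}.$$
This is \eqref{harnack}, because $1+\frac1\al=\frac{p+1}2$ and $1+\frac2\al=p$. The proof of Theorem \ref{thmA} is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
At each point of $B_R(a)\times(T-R^2,T)$, \eqref{harnack} gives $|\nabla\ell|+|\pa_t(\ell^2)|\le C$. This implies \eqref{lip}, so $\ell$ extends continuously to $t=T$. If $(a,T)$ is a blow up point, then $\ell(a,T)=0$. Therefore
$$u(z)+R^{-\al}\ge\big(C\|z-(a,T)\|\big)^{-\al},$$
and \eqref{lower} follows.
\end{proof}

\section{Resolution in dimension three}\label{sec4}

We now take $d=3$. The starting point is that $\int|\pa_tu|^2dx$ is then subcritical for the scaling. At a time when this quantity is bounded, the solution is stationary at all small scales. We first identify the possible stationary limits.

\subsection{Stationary limits}

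Given a center $a$, write $v(x)=r^{-\al}\phi(\tau,\theta)$ with $x=a+r\theta$ and $r=e^\tau$. Let
$$b=\al(1-\al),\qquad\sigma=\tfrac12-\al>0,\qquad\Lambda_a=\al+(x-a)\cdot\nabla .$$
The equation $\Delta v+v^p=f$ becomes
$$\phi_{\tau\tau}+2\sigma\phi_\tau+\Delta_{\mathbb S^2}\phi-b\phi+\phi^p=r^{2+\al}f .$$
Consider the classical Emden--Fowler energy
$$\Theta_a(r)=\int_{\mathbb S^2}\Big(-\frac12\phi_\tau^2+\frac12|\nabla_\theta\phi|^2+\frac b2\phi^2-\frac{\phi^{p+1}}{p+1}\Big).$$
For smooth $v$, it satisfies
\begin{equation}\label{EF}
\frac{d\Theta_a}{d\tau}=\int_{\mathbb S^2}\big(2\sigma\phi_\tau^2-r^{2+\al}f\phi_\tau\big)\ge\sigma\int_{\mathbb S^2}\phi_\tau^2-Cr^{4+2\al}\int_{\mathbb S^2}f^2 .
\end{equation}
Note that $\phi_\tau=r^\al\Lambda_av$.

Let $\mathcal S$ be the set of functions $V:\R^3\to(0,\infty]$ with the following properties, for some constant $C_0$.
\begin{itemize}
\item[(a)] The function $\ell=V^{-1/\al}$ is $C_0$-Lipschitz, and $\int_{B_r(x)}V^p\le C_0r^{1-\al}$ for every ball.
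\item[(b)] $\Delta V+V^p=0$ outside the closed set $\Sigma=\{V=\infty\}$.
\item[(c)] If the spheres of center $a$ and radii $r_1<r_2$ do not meet $\Sigma$, then
$$\Theta_a(r_2)-\Theta_a(r_1)\ge\sigma\int_{\{r_1<|x-a|<r_2\}\setminus\Sigma}|\Lambda_aV|^2|x-a|^{2\al-3}dx .$$
\end{itemize}

\begin{lemma}[Rigidity]\label{lemS}
Every $V\in\mathcal S$ is a translate of $\Phi_*$ or of some $Q_\mu$.
\end{lemma}

\begin{proof}
Constants may depend on $C_0$ in this proof.

\step{1}{Good spheres}
Let $r>0$ and $0<\delta<1$. If $\ell(x)\le\delta r$, then (a) gives
$$\int_{B_{\delta r}(x)}V^p\ge c(\delta r)^{3-\al p}=c(\delta r)^{1-\al}.$$
By the integral bound in (a), the set $\{\ell\le\delta r\}\cap B_{2r}(a)$ is covered by at most $C\delta^{\al-1}$ balls of radius $2\delta r$. The sum of their diameters is at most $C\delta^\al r$. Letting $\delta\to0$, we see that $\Sigma$ contains no segment.

Now fix $\delta$ with $C\delta^\al<1$. There is $r'\in(r,2r)$ such that $\ell>\delta r$ on $\pa B_{r'}(a)$. On this sphere $V+r|\nabla V|\le Cr^{-\al}$, so $|\Theta_a(r')|\le C$. By (c), $\Theta_a$ is nondecreasing on the set of radii whose spheres avoid $\Sigma$. It therefore has finite limits $\Theta_a(0)$ and $\Theta_a(\infty)$, and
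\begin{equation}\label{total}
\sigma\int_{\R^3\setminus\Sigma}|\Lambda_aV|^2|x-a|^{2\al-3}dx\le\Theta_a(\infty)-\Theta_a(0)<\infty .
\end{equation}

\step{2}{Homogeneous solutions}
Suppose that $V$ satisfies (a), (b), and $\Lambda_0V=0$ outside $\Sigma$. On each ray, $\ell(x)/|x|$ is continuous, and locally constant where it is positive. It is therefore constant on the ray. Since $\Sigma$ contains no segment, $\Sigma=\{0\}$. Thus $V=r^{-\al}\phi(\theta)$, where $\phi$ is a smooth positive solution of
$$\Delta_{\mathbb S^2}\phi-b\phi+\phi^p=0 .$$
By \cite[Theorem 6.1]{BV}, all such solutions are constant as soon as $p>1$ and $0<(p-1)b<2$. Here $(p-1)b=2(1-\al)$, so $V=\Phi_*$.

\step{3}{Conclusion}
Let $r_j\to\infty$, or let $r_j\to0$ and $a\in\Sigma$. In both cases $\ell(a)/r_j\to0$. By (a), a subsequence of $r_j^\al V(a+r_j\cdot)$ converges in $[0,\infty]$ to a function satisfying (a) and (b). The convergence is $C^1$ where the limit is finite. By \eqref{total} and step 2, the limit is $\Phi_*$. Hence $\Theta_a(\infty)$ is the constant value of $\Theta_0$ for $\Phi_*$, and so is $\Theta_a(0)$ if $a\in\Sigma$.

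If $\Sigma$ contains a point $a$, then \eqref{total} gives $\Lambda_aV=0$, and $V=\Phi_*(\cdot-a)$ by step 2. If $\Sigma$ is empty, then $V$ is smooth, and we have shown that
\begin{equation}\label{slow}
V/\Phi_*\to1\quad\text{and}\quad|\nabla V|\le C|x|^{-1-\al}\quad\text{as }|x|\to\infty .
\end{equation}
Such a solution is radial about some point by Zou's theorem \cite{Zo}. Appendix \ref{app} gives a short proof of this case. Uniqueness for the radial ODE then shows that $V$ is a translate of some $Q_\mu$.
\end{proof}

\subsection{Description of a concentration point}

\begin{lemma}[Single bubble]\label{lembubble}
Let $u_k\ge0$ be solutions in $P_2$ such that
$$\sup_k\int_{B_1}|\pa_tu_k(x,0)|^2dx<\infty,$$
and let $v_k=u_k(\cdot,0)$.

\noindent{\em 1. Limits at small scales}: if $a_k\to0$, $r_k\to0$ and $\liminf r_k^\al v_k(a_k)>0$, then a subsequence of $r_k^\al v_k(a_k+r_k\cdot)$ converges in $[0,\infty]$ to a translate of $\Phi_*$ or of some $Q_\mu$.

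\noindent{\em 2. Core and neck}: if $v_k(0)\to\infty$, then along a subsequence there are $x_k\to0$ and $\mu_k\to0$ such that
\begin{equation}\label{neck}
\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \sup_{|x|\le\delta}\Big|\frac{v_k(x)}{Q_{\mu_k}(x-x_k)}-1\Big|=0 .
\end{equation}
\end{lemma}

\begin{proof}
\step{1}{Limits at small scales}
The function $V_k=r_k^\al v_k(a_k+r_k\cdot)$ satisfies $\Delta V_k+V_k^p=f_k$ in $B_{1/(2r_k)}$, with
$$\int_{B_{1/(2r_k)}}f_k^2\le r_k^{1+2\al}\int_{B_1}|\pa_tu_k(x,0)|^2dx\to0 .$$
By \eqref{harnack}, the functions $(V_k+r_k^\al)^{-1/\al}$ are uniformly Lipschitz on these balls. They are bounded at the origin by assumption. So a subsequence of $V_k$ converges in $[0,\infty]$ to some $V>0$, and $V^{-1/\al}$ is Lipschitz. By the Hessian bound in \eqref{harnack}, the convergence is $C^1$ on compact subsets of $\{V<\infty\}$. This gives (b).

Testing the equation for $V_k$ as in the proof of \eqref{Lp} yields
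$$\int_{B_r(x)}V_k^p\le Cr^{1-\al}+C\int_{B_{2r}(x)}|f_k| ,$$
and Fatou's lemma gives (a). Integrating \eqref{EF} between two spheres that avoid $\{V=\infty\}$ and using Fatou's lemma again gives (c). Thus $V\in\mathcal S$, and Lemma \ref{lemS} proves the first claim.

\step{2}{The core}
Apply step 1 with $a_k=0$ and $r_k=v_k(0)^{-1/\al}$. The limit equals $1$ at the origin and has a unique maximum point $\xi$, with value in $[1,\infty]$. Let $x_k$ maximize $v_k$ on the closed ball of center $r_k\xi$ and radius $r_k$, and set $\mu_k=v_k(x_k)^{-1/\al}$. Then $x_k/r_k\to\xi$ and $\limsup\mu_k/r_k\le1$.

Apply step 1 again, now at $(x_k,\mu_k)$. The new limit equals $1$ at the origin and is at most $1$ on $B_{1/2}$. The only possibility is $Q$. Hence
\begin{equation}\label{core}
\mu_k^\al v_k(x_k+\mu_k\cdot)\to Q\quad\text{locally uniformly}.
\end{equation}

\step{3}{The neck}
If \eqref{neck} fails, there are a subsequence and points $x_k'\to0$ such that $v_k(x_k')/Q_{\mu_k}(x_k'-x_k)$ stays away from $1$. Let $r_k'=|x_k'-x_k|$. By \eqref{core}, $r_k'/\mu_k\to\infty$. Apply step 1 at $(x_k,r_k')$. The limit is infinite at the origin, so it is $\Phi_*$. Therefore $v_k(x_k')/\Phi_*(x_k'-x_k)\to1$. Since $Q/\Phi_*\to1$ at infinity, this is a contradiction.
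\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Rescaling $u$ about $(a,T)$ only translates $w$ in $s$. So we may assume that $u$ is defined in $B_4(a)\times(T-16,T)$. Let $\mathcal T$ be given by Lemma \ref{lemmono} with $L=2$.

\step{1}{Self similar limits}
Let $s_k\to+\infty$ be any sequence. Set $\la_k=e^{-s_k}$ and $u_k=u_{(a,T),\la_k}$, so that
$$w(y,s_k+s)=e^{-\al s}u_k\big(e^{-s}y,-\tfrac12e^{-2s}\big).$$
By Corollary \ref{cor}, the functions $(u_k+(\la_k/2)^\al)^{-1/\al}$ are uniformly Lipschitz for the parabolic distance and vanish at $(0,0)$. A subsequence converges locally uniformly on $\R^3\times(-\infty,0)$ to a function $\ell$ with $\ell(z)\le C\|z\|$. Thus $u_k\to U=\ell^{-\al}$ in $[0,\infty]$. On $\{U<\infty\}$ the convergence is locally $C^{2,1}$, and $U$ solves \eqref{heat}.

Since $\int_1^\infty D\,ds<\infty$, the limit of $w(y,s_k+s)$ has zero $s$-derivative wherever it is finite. By continuity, it does not depend on $s$. Call it $W(y)$. Then
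$$U(x,t)=\la^{-\al}W(x/\la),\qquad\la=\sqrt{-2t},\qquad W(y)\ge c(1+|y|)^{-\al},$$
and $W$ solves the self similar equation outside $\Sigma=\{W=\infty\}$.

Changing $s_k$ by $o(1)$ does not change $W$. As $\mathcal T$ has finite measure, every such limit is also a limit along times outside $\mathcal T$.

\step{2}{Location of the singular points}
We claim that $\Sigma\subset B_{R_0}$ for some $R_0=R_0(p)$. By \eqref{energy}, \eqref{Lp} and Fatou's lemma, if $\overline{K_{2r}(z)}\subset\{t<0\}$ then
\begin{equation}\label{limitbounds}
\iint_{K_r(z)}U^p\le Cr^{3-\al},\qquad\iint_{K_r(z)\cap\{U<\infty\}}|\pa_tU|^2\le Cr^{1-2\al}.
\end{equation}
Suppose that $\bar y\in\Sigma$ and that $r=1/|\bar y|$ is small. Then $U$ is infinite on the curve $(\sqrt{-2t}\,\bar y,t)$. Let $z_i$ be the points of this curve at the times
$$t_i=-\tfrac12+3ir^2,\qquad0\le i\le\frac1{30r}.$$
The cylinders $K_r(z_i)$ are disjoint and contained in $K_{1/4}((\bar y,-\frac12))$. By \eqref{limitbounds}, the integral of $|\pa_tU|^2$ over one of them is at most $Cr$. The corresponding function $\widetilde U=U_{z_i,r}$ satisfies
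$$\iint_{K_1\cap\{\widetilde U<\infty\}}|\pa_t\widetilde U|^2\le Cr^{2\al},\qquad\iint_{K_1}\widetilde U^p\le C .$$

If the claim is false, this construction can be carried out with $r\to0$, for a sequence of solutions and limits. A subsequence of the functions $\widetilde U^{-1/\al}$ converges on $K_1$ to a function $\tilde\ell$ which is Lipschitz for the parabolic distance. We have $\pa_t\tilde\ell=0$ wherever $\tilde\ell>0$, so $\tilde\ell$ does not depend on $t$. The rescaled singular curves converge to $(-t\mathbf e,t)$ for some unit vector $\mathbf e$. Hence $\tilde\ell$ vanishes on a segment of $\R^3$. But then $\tilde\ell^{-\al p}=\tilde\ell^{-2-\al}$ is not integrable, which contradicts the bound on $\iint\widetilde U^p$. The claim is proved.

\step{3}{Number of singular points}
Assume from now on that $s_k\notin\mathcal T$. We have
$$\pa_tu_k(y,-\tfrac12)=(\pa_sw+\Lambda w)(y,s_k).$$
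So \eqref{good} gives, for large $k$,
\begin{equation}\label{slice}
\int_{B_{R_0+1}}|\pa_tu_k(y,-\tfrac12)|^2dy\le C .
\end{equation}
We claim that the distance between two points of $\Sigma$ is bounded below in terms of $p$. Otherwise there are solutions $u^i$, with limits $W^i$ that are infinite at two points $\xi_i\ne\xi_i'$, and $r_i=|\xi_i-\xi_i'|\to0$. For each $i$, choose $k$ so large that \eqref{slice} holds, that $u^i_k$ is defined in $P_2((\xi_i,-\frac12))$, and that $r_i^\al u^i_k(\cdot,-\frac12)\ge i$ at both points. Translate $(\xi_i,-\frac12)$ to the origin and apply the first part of Lemma \ref{lembubble} at scale $r_i$. The limit is infinite at two distinct points, which is impossible.

Together with step 2, this shows that $\Sigma=\{y_1,\dots,y_J\}\subset B_N$ with $J\le N$, for some $N=N(p)$.

\step{4}{Conclusion}
We have $w(y_j,s_k)\to\infty$ for each $j$. By \eqref{slice}, the second part of Lemma \ref{lembubble} applies at $(y_j,-\frac12)$. It provides $y_{j,k}\to y_j$ and $\mu_{j,k}\to0$ such that
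\begin{equation}\label{neckj}
\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \sup_{B_\delta(y_j)}\Big|\frac{w(y,s_k)}{Q_{\mu_{j,k}}(y-y_{j,k})}-1\Big|=0 .
\end{equation}
Moreover $Q_{\mu_{j,k}}(y-y_{j,k})\to\Phi_*(y-y_j)$ locally uniformly for $y\ne y_j$. Letting $k\to\infty$ in \eqref{neckj} shows that $W(y)/\Phi_*(y-y_j)\to1$ as $y\to y_j$. The convergence \eqref{resolution} holds on compact subsets of $\R^3\setminus\Sigma$ by step 1, and \eqref{neckj} makes it uniform near $\Sigma$.

Finally, if $w$ stays bounded on every ball as $s\to+\infty$, then every limit $W$ is finite and $J=0$. If instead $\sup_{B_A}w(\cdot,s_k)\to\infty$ for some $A$ and some $s_k\to+\infty$, then the limit given by step 1 is infinite somewhere. It is also a limit along times outside $\mathcal T$, and $J\ge1$ for those times. This concludes the proof of Theorem \ref{thmB}. \qed

\appendix

\section{Radial symmetry under slow decay}\label{app}

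Let $V>0$ be a smooth solution of $\Delta V+V^p=0$ in $\R^3$ satisfying \eqref{slow}. Place the origin at a maximum point of $V$. We show by moving planes that $V$ is radial.

Since $pb=2-\al-\al^2<2$, there is $R>0$ such that
$$pV^{p-1}<\frac2{(1+|x|)^2}\quad\text{for }|x|\ge R .$$
For $h\ge0$, let $H_h=\{x_1>h\}$ and let $x^h$ be the reflection of $x$ across $\pa H_h$. On $\overline{H_h}$, set
$$\omega_h(x)=V(x)-V(x^h),\qquad\varphi_h(x)=\frac{x_1-h+1}{|x-(h-1)e_1|}>0 .$$
There $|x-(h-1)e_1|\le1+|x|$, so that
$$-\Delta\varphi_h=\frac{2\varphi_h}{|x-(h-1)e_1|^2}\ge\frac{2\varphi_h}{(1+|x|)^2}.$$

For large $|x|$, \eqref{slow} gives $|\omega_h|\le C_h(x_1-h)|x|^{-1-\al}$. Indeed, use the gradient bound if $x_1-h\le|x|/4$, and the decay of $V$ otherwise. Hence $\omega_h/\varphi_h\to0$ at infinity. If $\omega_h$ is positive somewhere, then $\omega_h/\varphi_h$ has a positive maximum at an interior point. At that point
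$$\frac{2\omega_h}{(1+|x|)^2}\le-\Delta\omega_h\le pV^{p-1}\omega_h ,$$
so the point lies in $B_R$. In particular $\omega_h\le0$ for $h\ge R$.

Let $h_0\ge0$ be the least number such that $\omega_h\le0$ for all $h\ge h_0$. By the strong maximum principle and Hopf's lemma, for each $h\ge h_0$ either $\omega_h\equiv0$, or
\begin{equation}\label{strict}
\omega_h<0\ \text{ in }H_h\qquad\text{and}\qquad\pa_1V<0\ \text{ on }\pa H_h .
\end{equation}
Assume that $h_0>0$. There are $h_i\uparrow h_0$ and $x_i\in H_{h_i}\cap B_R$ with $\omega_{h_i}(x_i)>0$. A limit point of the $x_i$ shows that \eqref{strict} fails for $h=h_0$. So $\omega_{h_0}\equiv0$, and $2h_0e_1$ is a maximum point of $V$. Then \eqref{strict} also fails for $h=2h_0$. Thus $V$ is symmetric about two parallel planes, hence periodic, which contradicts \eqref{slow}.

Therefore $h_0=0$ and $\omega_0\le0$. This holds in every direction, so $V$ is symmetric about every plane through the origin.

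\end{document}
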